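\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ingredient}{Ingredient}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\bk}{{\boldsymbol\kappa}}
\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}

\begin{document}

\title[Exceptional pins]{A sharp bound for exceptional pins below dimension $(d+1)/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call $y\in\R^d$ an exceptional pin for a Borel set $E\subset\R^d$ if $\{|x-y|:x\in E\}$ has Lebesgue measure zero. We prove that in every dimension $d\ge2$ there is $c_d>0$ such that the exceptional pins have Hausdorff dimension at most $d-\dimH E$ whenever $\dimH E>\frac{d+1}2-c_d$. This bound cannot be improved. The classical estimate for spherical averages gives it for $\dimH E\ge\frac{d+1}2$. The proof shows that the loss in $L^2$ ball inflation comes from a few radii and a few waves, and estimates those waves in $L^1$.
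\end{abstract}

\maketitle

\section{Introduction}

For $E\subset\R^d$ and $y\in\R^d$, write $\Delta_y(E):=\{|x-y|:x\in E\}$. We study the set of exceptional pins
\[ \cE(E):=\{y\in\R^d: |\Delta_y(E)|=0\}. \]
By analogy with orthogonal projections onto lines, one expects that
\begin{equation}\label{conj}
\dimH\cE(E)\le d-\dimH E
\end{equation}
when $\dimH E>d/2$. This is a strong form of the pinned Falconer conjecture, since it forces $E\not\subset\cE(E)$. Spherical averages give \eqref{conj} when $\dimH E\ge\frac{d+1}2$. Our main result passes this threshold in all dimensions, with no regularity assumption on $E$ or on the pins.

\begin{theorem}\label{main}
For every $d\ge2$ there is $c_d>0$ such that every Borel set $E\subset\R^d$ with
\[ \dimH E>\frac{d+1}2-c_d \]
satisfies $\dimH\cE(E)\le d-\dimH E$.
\end{theorem}

One consequence is the optimal condition in Falconer's problem for two sets, in a new range.

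\begin{corollary}
Let $A,B\subset\R^d$ be Borel sets with $\dimH A+\dimH B>d$ and $\dimH B<\frac{d-1}2+c_d$. Then $|\Delta_y(A)|>0$ for some $y\in B$. In particular, $\{|x-y|:x\in A,\ y\in B\}$ has positive Lebesgue measure.
\end{corollary}

\begin{proof}
The hypotheses give $\dimH A>\frac{d+1}2-c_d$. Hence $\dimH\cE(A)\le d-\dimH A<\dimH B$.
\end{proof}

\begin{remark}\label{sharp}
The bound is sharp. Write $x=(x',x_d)$ and $\Psi(x)=(x',|x|^2)$. This map is locally bi-Lipschitz on each of $\{x_d>0\}$, $\{x_d=0\}$ and $\{x_d<0\}$, so it preserves dimension. For $y=(y',0)$ we have
\[ |x-y|^2=\Psi(x)\cdot(-2y',1)+|y|^2. \]
Thus pins in a hyperplane correspond to projections of $\Psi(E)$ onto lines. Falconer \cite{F82} proved that a Borel set of dimension $s>1$ has null projections in a set of directions of dimension at most $d-s$, and this value is attained; see also \cite[Chapter 5]{M15}.
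\end{remark}

\begin{remark}
We do not prove the pinned Falconer conjecture, which would follow from $c_d=\frac12$. Our $c_d$ is effective but small, and we have not optimized it.
\end{remark}

\subsection{Historical results}
Falconer \cite{F85} asked whether a compact set of dimension greater than $d/2$ determines a set of distances of positive measure. This was recently answered affirmatively by OpenAI \cite{OAI}; see also \cite{ILLLR,BIY}. That theorem does not produce a pin. Pins with $|\Delta_y(E)|>0$ were found inside $E$ above dimension $5/4$ in the plane by Guth, Iosevich, Ou and Wang \cite{GIOW}, and above $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$ by Du, Ou, Ren and Zhang \cite{DORZ}.

Peres and Schlag \cite{PS} proved that $\dimH\cE(E)\le d+1-\dimH E$. Liu \cite{L19} showed that
\[ \dimH\cE(E)\le\inf\{s:\dimH E+\beta_d(s)>d\}, \]
where $\beta_d(s)$ is the decay exponent for the spherical averages of $|\wh\nu|^2$ over $s$-dimensional measures $\nu$. Mattila \cite{M87} had proved that $\beta_d(s)=s$ for $s\le\frac{d-1}2$, and together these results give \eqref{conj} for $\dimH E\ge\frac{d+1}2$. For $s>\frac{d-1}2$, the estimates of Wolff \cite{W99} and of Du and Zhang \cite{DZ} lose a power of the frequency, as do the decoupling estimates in \cite{GIOW,DORZ}.

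Liu \cite{L26} avoided this loss for planar sets with equal Hausdorff and packing dimensions, using a multiscale good-bad decomposition. Gan, Liu and Wu \cite{GLW} organized the argument as an $L^2$ ball inflation, which is lossless on some ranges of scales and not on others. Their paper is our starting point. We keep the term that causes the loss and examine its dependence on the frequency.

\subsection{Structure of the paper}
Section~\ref{s2} explains the strategy. Section~\ref{s3} reduces Theorem~\ref{main} to a statement about measures, and Section~\ref{s4} proves a radial projection estimate. In Section~\ref{s5} we remove the bad part, and in Section~\ref{s6} we carry out the ball inflation. Section~\ref{s7} counts the exceptional radii and Section~\ref{s8} estimates a single wave. Section~\ref{s9} completes the proof.

\subsection{Notation}
We fix
\[ m=\frac{d-1}2,\qquad \ga=\frac1{4d},\qquad p=m+\ga,\qquad k=\lceil d/2\rceil. \]
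The open $t$-neighborhood of $X$ is $N_t(X)$, and $|X|_t$ is the $t$-covering number. The line through $x$ and $y$ is $\ell_{x,y}$, and $\om(x,y)=(x-y)/|x-y|$. We write $\nu_Q$ for the unnormalized restriction of $\nu$ to $Q$, and $\wh\nu(\xi)=\int e^{-i\xi\cdot y}d\nu(y)$.

There will be one large parameter $D$. Constants in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of $D$, but may depend on the measures and the other parameters. The letter $C$ denotes constants that depend \emph{only on $d$}, and $A\lessapprox B$ means $A\lesssim D^CB$. An error is \emph{negligible} if it is $O(D^{-N})$ for all $N$. We omit such errors from displayed inequalities.

\section{An overview of the proof}\label{s2}

\subsection{The three ingredients}
Let $\mu$ be an $a$-dimensional measure on $E$ and let $\nu$ be a $b$-dimensional measure on the pins, where $a+b>d$ and $b=m+\eta$. The $L^2$ method would succeed if
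\begin{equation}\label{dream}
\int_{S^{d-1}}|\wh{f\nu}(r\om)|^2d\om\lesssim R^{-b}\|f\|_{L^2(\nu)}^2\qquad(r\sim R)
\end{equation}
held after the bad wave packets were removed. We do not prove \eqref{dream}. We describe instead how it can fail. For a cube $Q$ of side $\rho$, put $P=R\rho$.

\begin{ingredient}[Ball inflation with remainders]
The left side of \eqref{dream} is controlled by the right side plus quadratic forms $\langle O_Q(r)f,f\rangle$, one for each cube $Q$. At most about $P^{2\eta}$ eigenvalues of $O_Q(r)$ exceed $R^{-b}$ in absolute value.
\end{ingredient}

\begin{ingredient}[Few exceptional radii]
For each $Q$, the radii $r\sim R$ with $\|O_Q(r)\|>R^{-b}$ lie in $P^{C\eta}$ intervals of length $1/\rho$, out of a total of about $P$ such intervals.
\end{ingredient}

\begin{ingredient}[One wave is small]
A wave of a single frequency issued from $Q$ gains a factor $P^{-c}$ in $L^1(\mu)$ over the trivial bound, where $c>0$ depends only on $d$.
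\end{ingredient}

So each cube carries $P^{C\eta}$ exceptional waves, and for small $\eta$ we can sum them by the triangle inequality. It does not matter that the exceptional radii change from cube to cube. What remains is orthogonal to the exceptional waves and obeys \eqref{dream}.

The kernel of $O_Q(r)$ oscillates like $e^{ir|y-y'|}$. The idea of passing from spherical averages back to distances between nearby points comes from \cite{OAI}, as does the decreasing family of pair sets in Section~\ref{s4}. For Ingredient 2 we use the Hal\'asz--Montgomery method \cite{Mon}: many exceptional radii force large values at their differences. Counting large values through the gaps between them is an idea of Bentkus and G\"otze \cite{BG}.

\subsection{Parameters}
The number $\eta$ is small in terms of $d$. The integer $K$ is large in terms of $d$, $\eta$ and $a+b-d$, and $J=K^2$. Finally, $D=2^n$ tends to infinity. Put
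\[ R=D^J,\qquad \lambda=D^{1/J},\qquad \rho_j=D^{-j},\qquad P_j=R\rho_j,\qquad \al_j=DP_j^{-1/2}. \]
Let $\cD_j$ be the dyadic cubes of side $\rho_j$ in $[0,1)^d$, and let $Q_j(y)\in\cD_j$ be the one containing $y$. The children of $Q\in\cD_j$ are the cubes of $\cD_{j+1}$ inside it. Since $K$ is large, each factor $D^C$ that occurs below is at most $P_j^{\eta/2}$ when $j\le J-K$.

\section{A standard reduction}\label{s3}

Note that $k+1\le d$ and $k-1\le m\le k-\frac12$.

\begin{proposition}\label{reduced}
There is $c_d>0$ with the following property. Let $0<\eta<c_d$, $b=m+\eta$ and $d-b<a\le m+1$. Let $\mu,\nu$ be probability measures with compact supports in $[0,1)^d$. Let $x\mapsto\bar x$ be an orthogonal projection onto a subspace $\R^{k+1}$. Suppose that the projected measures $\bar\mu,\bar\nu$ have disjoint supports, that
\begin{equation}\label{frost}
\bar\mu(B(x,t))\lesssim t^a,\qquad\bar\nu(B(x,t))\lesssim t^b,
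\end{equation}
and that $\bar\nu$ gives no mass to any hyperplane of $\R^{k+1}$. Then $|\Delta_y(\supp\mu)|>0$ for some $y\in\supp\nu$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
By \cite{L19,M87} we may assume that $\dimH E\le m+1$. If the conclusion fails, choose $b$ and $a$ with
\[ d-\dimH E<b<\min\{\dimH\cE(E),\,m+c_d\},\qquad d-b<a<\dimH E. \]
Take a compact $E'\subset E$ of dimension greater than $a$. The function $y\mapsto|\Delta_y(E')|$ is upper semicontinuous, so $\cE(E')\supset\cE(E)$ is Borel. It contains a compact set $F$ of dimension greater than $b$.

By Frostman's lemma and the projection theorem for energies \cite{M15}, there are measures $\mu$ on $E'$ and $\nu$ on $F$, and a projection, such that $\bar\mu$ has finite $a$-energy and $\bar\nu$ has finite $b$-energy. Restrict to small compact sets on which the corresponding potentials are bounded, normalize, and rescale. This gives \eqref{frost} and disjoint supports.

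If $\bar\nu$ charges a hyperplane, then $F$ meets a hyperplane of $\R^d$ in a set of dimension at least $b>d-\dimH E'$. This contradicts Falconer's theorem in Remark~\ref{sharp}. Otherwise Proposition~\ref{reduced} contradicts $F\subset\cE(E')$.
\end{proof}

From now on $\mu$ and $\nu$ are as in Proposition~\ref{reduced}. They inherit the ball conditions \eqref{frost}.

\section{Thin tubes}\label{s4}

We need the radial projections of $\mu$ to have dimension greater than $m$ by an amount independent of $\eta$. The first lemma is a version of an argument of Orponen \cite{O19} and Shmerkin \cite[Appendix B]{S23}.

\begin{lemma}\label{planes}
There are $e_0>0$ and a compact set $G\subset\supp\mu\times\supp\nu$ with $\mu\times\nu(G)>0$ such that the following holds. If $(x,y)\in G$ and $W\subset\R^{k+1}$ is a hyperplane with $\bar x,\bar y\in N_t(W)$, then $\bar\nu(N_t(W))\lesssim t^{e_0}$.
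\end{lemma}

\begin{proof}
We work in a fixed ball of $\R^{k+1}$ containing both supports. Put $e_1=b-k+1>0$ and $e=e_1/20$. If $W,W'$ are at distance at least $s$ in the affine Grassmannian, then $N_t(W)\cap N_t(W')$ lies within $O(t/s)$ of a $(k-1)$-plane. By \eqref{frost}, its $\bar\mu$- and $\bar\nu$-measures are $\lesssim(t/s)^{e_1}$.

Call $W$ $t$-heavy if $\bar\nu(N_t(W))>t^e$. By inclusion-exclusion, a maximal $t^{1/2}$-separated family of $t$-heavy hyperplanes has $\lesssim t^{-e}$ members. Suppose a point is within $t$ of two $t$-heavy hyperplanes that are $t^{1/4}$-separated. Then it is within $O(t^{1/2})$ of two members of the family that are $\frac12t^{1/4}$-separated. Such points have $\bar\mu$-measure $\lesssim t^{e_1/4-2e}$.

Let $t_i=2^{-5^i}$, and let $H_i=H_i(x)$ be the union of the slabs $N_{t_i}(W)$ that contain $\bar x$ and have $W$ $t_i$-heavy. By the Borel--Cantelli lemma, for $\mu$-almost every $x$ and all large $i$, these hyperplanes are within $t_i^{1/4}$ of one another. If $W$ is one of them, then $H_i\subset N_{t_{i-1}}(W)$. So either $\bar\nu(H_i)\le t_{i-1}^e$, or $W$ is $t_{i-1}$-heavy and $H_i\subset H_{i-1}$. For large $i_0$ it follows that
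\[ \bar\nu\Big(\bigcup_{i\ge i_0}H_i\Big)\le\bar\nu(H_{i_0})+\sum_{i\ge i_0}t_i^e. \]
This tends to zero, because $\sup_W\bar\nu(N_t(W))\to0$ by compactness.

Fix a large $i_0$, and let $G$ consist of the pairs with $\bar y\notin H_i(x)$ for all $i\ge i_0$. This set is compact and has positive measure. If $t_{i+1}<t\le t_i$ with $i\ge i_0$, a hyperplane as in the statement is not $t_i$-heavy. Hence $\bar\nu(N_t(W))\le t_i^e\le t^{e/5}$.
\end{proof}

Let $\Gamma_D$ be the union of the products of two dyadic $D^{-1}$-cubes that meet $G$. These sets decrease to $G$ as $D\to\infty$. The next proof is the usual Loomis--Whitney argument; compare \cite{S23,SW}.

\begin{lemma}\label{tubes}
There is $c>0$ such that, outside a set of $\mu\times\nu$-measure $\lesssim D^{-c}$, every $(x,y)\in\Gamma_D$ satisfies
\begin{equation}\label{mulight}
\mu(N_\beta(\ell_{x,y}))\le D^p\beta^p\qquad\text{for all dyadic }\beta\in[R^{-1},1].
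\end{equation}
\end{lemma}

\begin{proof}
Only the $O(\log D)$ values $\beta\le D^{-1}$ need attention. Fix one, and let $B$ be the set of $(x,y)\in\Gamma_D$ with $\bar\mu(N_\beta(\ell_{\bar x,\bar y}))>\beta^p$. Suppose that $\mu\times\nu(B)\ge2\epsilon$, where $\epsilon=D^{-2c}$. Put $t=\epsilon^{2/e_0}$, which exceeds $D^{-1}$ when $c$ is small.

By Lemma~\ref{planes}, the fiber $B_x$ satisfies $\nu\{y\in B_x:\bar y\in N_t(W)\}\lesssim\epsilon^2$ for every hyperplane $W\ni\bar x$. The points $x$ with $\nu(B_x)\ge\epsilon$ have measure at least $\epsilon$. For such $x$, choose $y_0,\dots,y_k\in B_x$ in turn, with $\bar y_i$ at distance at least $t$ from the affine span of $\bar x,\bar y_0,\dots,\bar y_{i-1}$. Each choice has measure at least $\epsilon/2$. By Fubini's theorem there are a fixed tuple $(y_i)$ and a set $X$ with $\mu(X)\gtrsim\epsilon^{k+2}$ such that
\[ (x,y_i)\in B\text{ for all }i,\qquad|\det(\bar y_0-\bar x,\dots,\bar y_k-\bar x)|\ge t^{k+1}\qquad(x\in X). \]
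The supports are separated, so for each $i$ the set $\bar X$ is covered by $O(\beta^{-p})$ cones of aperture $\beta$ with vertex $\bar y_i$.

Fix $x_0\in X$ and write $\bar x=\bar x_0+\sum u_i(\bar y_i-\bar x_0)$. The projective map $\bar x\mapsto u/(1-\sum u_i)$ sends lines through $\bar y_i$ to lines parallel to the $i$th axis. The denominator is the ratio of the determinants above for $x$ and for $x_0$. So the map is $O(t^{-C})$-bi-Lipschitz on $\bar X$, and each coordinate hyperplane projection of the image has $\beta$-covering number $\lesssim t^{-C}\beta^{-p}$. The Loomis--Whitney inequality and \eqref{frost} give
\[ \epsilon^{k+2}\lesssim\beta^a|\bar X|_\beta\lesssim t^{-C}\beta^{a-p(k+1)/k}. \]
Since $k\ge d/2$, we have $p(k+1)/k\le m+1-\frac1{2d}$, which is less than $a$ when $\eta<\frac1{2d}$. As $\beta\le D^{-1}$, this is a contradiction for small $c$ and large $D$.
\end{proof}

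\section{Multiscale good-bad decomposition}\label{s5}

We use a version of the decomposition in \cite{L26,GLW}. Put $J'=J-4$, so that $\al_j\le D^{-1}$ for $j\le J'$. For $j<J'$ and $q\in\cD_{j+1}$, let $\nu^q$ be the restriction of $\nu$ to those children of the parent of $q$ that do not touch $q$. Call a line $\ell$ \emph{$q$-light} if
\[ \nu^q(N_{\beta\rho_j}(\ell))\le D^{2p+1}\beta^p\rho_j^b\qquad\text{for all dyadic }\beta\in[\al_j,1]. \]
When $j=0$ we also require $\ell$ to satisfy \eqref{mulight}. A pair $(x,y)$ is \emph{good} if $\ell_{x,y}$ is $Q_{j+1}(y)$-light for all $j<J'$.

Fix $y$, and consider only those $x$ for which \eqref{mulight} holds. Let $q=Q_{j+1}(y)$ and $y'\in\supp\nu^q$. The condition $y'\in N_{\beta\rho_j}(\ell_{x,y})$ confines $\pm\om(x,y)$ to a cap of radius $O(D\beta)$, so it holds on a set of $\mu$-measure $\lesssim D^{2p}\beta^p$. Integrate in $y'$, use Chebyshev's inequality, and sum over $j$ and $\beta$. With Lemma~\ref{tubes}, this gives some $c>0$ with
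\begin{equation}\label{badmass}
\mu\times\nu\{(x,y)\in\Gamma_D\text{ not good}\}\lesssim D^{-c}.
\end{equation}

For each $j\le J'$, cover $S^{d-1}$ by boundedly overlapping caps $\kappa$ of radius $\al_j$, called caps of level $j$. Let $\{\chi_\kappa\}$ be a smooth partition of unity adapted to them. Let $0\le\wt\chi_\kappa\le1$ be a bump equal to $1$ on $10\kappa$ and supported in $20\kappa$.

For $\kappa$ of level $j<J'$, we define $\psi_\kappa$ separately on each $q\in\cD_{j+1}$. Let $Z$ be the set of points of $q$ that lie on a $q$-light line with direction in $\kappa$. Let $Z'$ be the union of the lines that meet $Z$ and are parallel to the center of $\kappa$. On $q$, let $\psi_\kappa$ be the restriction of a function $\R^d\to[0,1]$ that is constant in this direction, equals $1$ on $Z'$, vanishes outside $N_{\al_j\rho_j}(Z')$, and is smooth at scale $\al_j\rho_j$. At level $J'$ put $\psi_\kappa=1$.

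Suppose that $y\in q$, that $\psi_\kappa(y)\ne0$, and that $\ell\ni y$ has direction within $O(\al_j)$ of $\pm\kappa$. Inside the parent of $q$, the line $\ell$ stays within $O(\al_j\rho_j)$ of a $q$-light line. So for all $\beta\ge\al_j$,
\begin{align}
\nu^q(N_{\beta\rho_j}(\ell))&\lessapprox\beta^p\rho_j^b,\label{light1}\\
\mu(N_\beta(\ell))&\lessapprox\beta^p\qquad\text{if }j=0.\label{light2}
\end{align}

A \emph{$j$-chain} is a sequence $\bk=(\kappa_j,\dots,\kappa_{J'})$ of caps of the indicated levels in which consecutive caps meet. Each cap begins $O(1)$ chains. Put $\chi_\bk=\prod_i\chi_{\kappa_i}$, $\psi_\bk=\prod_i\psi_{\kappa_i}$, and
\[ M(x,y)=\prod_{j\le J'}\ \sum_{\kappa\text{ of level }j}\chi_\kappa(\om(x,y))\psi_\kappa(y)=\sum_{0\text{-chains }\bk}\chi_\bk(\om(x,y))\psi_\bk(y). \]
Then $0\le M\le1$, and $M=1$ on good pairs.

We also sort the pins. The points $y$ with $\nu(Q_{i'}(y))<D^{-d(i'-i)-1}\nu(Q_i(y))$ for some $i<i'\le J$ have measure $\lesssim D^{-1}$, and we discard them. The rest fall into $O(1)$ \emph{uniform classes} $Y$, each with integers $n_0\le\dots\le n_J$ such that
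\begin{equation}\label{uniform}
D^{-n_i-1}<\nu(Q_i(y))\le D^{-n_i}\quad(y\in Y),\qquad n_{i'}-n_i\le d(i'-i)+2.
\end{equation}

Let $S_n$ be convolution on $\R$ with $2^{Jn}\phi(2^{Jn}\cdot)$, where $\wh\phi\in C_c^\infty$ is even and equals $1$ near $0$. For $D=2^n$, the operator $\Lambda=S_n-S_{n-1}$ localizes to frequencies $|r|\sim R$. The estimate for the good part is the following.

\begin{proposition}\label{good}
Let $0\le\mu'\le\mu$, let $Y$ be a uniform class, and let $g(y,t)$ be supported in $Y\times[-1,d]$ with $|g|\le1$. Then, with $\Lambda$ acting in $t$,
\[ \Big|\iint\Lambda g(y,|x-y|)\,M(x,y)\,d\mu'(x)\,d\nu(y)\Big|\lesssim D^{-d-1}. \]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{reduced}, assuming Proposition~\ref{good}]
Restrict $\mu$ to the fiber of $\Gamma_{2^n}$ over $y$, and let $\vartheta_n^y$ be the image of this restriction under $x\mapsto|x-y|$. The fiber depends only on $Q_1(y)$, and $\Lambda\vartheta_n^y$ has negligible mass outside $[-1,d]$. Apply Proposition~\ref{good} to each of the $D^d$ cubes and each class, and use \eqref{badmass} for the factor $1-M$. By duality,
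\[ \int\|(S_n-S_{n-1})\vartheta_n^y\|_{L^1}\,d\nu(y)\lesssim2^{-cn} \]
for some $c>0$. We have
\[ S_n\vartheta_n^y-S_{n-1}\vartheta_{n-1}^y=(S_n-S_{n-1})\vartheta_n^y+S_{n-1}(\vartheta_n^y-\vartheta_{n-1}^y). \]
The last terms are summable in $L^1$ because the measures $\vartheta_n^y$ decrease. Thus $S_n\vartheta_n^y$ converges in $L^1$ for $\nu$-almost every $y$. Its weak limit is the image of $\mu$ restricted to the fiber of $G$, which is therefore absolutely continuous. This measure is nonzero for a set of $y$ of positive measure.
\end{proof}

For the rest of the paper, fix $Y$. Functions $f$ belong to $L^2(\nu|_Y)$, with norm $\|f\|$, and $r\sim R$ is positive.

\section{Ball inflation with remainders}\label{s6}

Define the wave
\[ F_{f,r}(x)=\int f(y)e^{ir|x-y|}M(x,y)\,d\nu(y) \]
and the quantities
\[ \cN_j(f,r)=\sum_{Q\in\cD_j}\ \sum_{j\text{-chains }\bk}\int\wt\chi_{\kappa_j}(\om)\,|\wh{f\psi_\bk\nu_Q}(r\om)|^2d\om. \]
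Let $\zeta\in C_c^\infty(0,\infty)$ equal $1$ at all distances between $\supp\mu$ and $\supp\nu$. On $\supp\mu$ we have $F_{f,r}=\sum_\bk F_\bk$, a sum over $0$-chains, where $F_\bk$ is the convolution of $f\psi_\bk\nu$ with $e^{ir|v|}\chi_\bk(v/|v|)\zeta(|v|)$. This kernel has $L^1$ norm $\lesssim\al_0^{d-1}\lessapprox R^{-m}$. Since $R\al_0^2=D^2$, integration by parts shows that its Fourier transform is negligible outside
\begin{equation}\label{sector}
\{\xi:\ \xi/|\xi|\in10\kappa_0,\ \ ||\xi|-r|\le D^3\}.
\end{equation}
These sectors overlap boundedly. By Plancherel's theorem,
\begin{equation}\label{top}
\sum_\bk\|F_\bk\|_{L^2(\R^d)}^2\lessapprox\sup_{|r'-r|\le D^3}\cN_0(f,r').
\end{equation}

Color the children of $Q\in\cD_j$ with $2^d$ colors so that distinct children of one color do not touch. Let $O_Q(r)$ be the self-adjoint operator on $L^2(\nu|_{Q\cap Y})$ whose kernel is
\begin{equation}\label{kernel}
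\sum_{j\text{-chains }\bk}\psi_\bk(y)\psi_\bk(y')\int\wt\chi_{\kappa_j}(\om)e^{ir\om\cdot(y-y')}d\om
\end{equation}
when $y,y'$ lie in distinct children of the same color, and is zero otherwise. Put $O_j=\bigoplus_{Q\in\cD_j}O_Q$.

For such $y,y'$ we have $R|y-y'|\al_j^2\ge D$. So the integral in \eqref{kernel} is negligible unless $\pm\om(y,y')\in40\kappa_j$, which leaves $O(1)$ chains. The kernel is therefore $\lessapprox P_j^{-m}$, and its $r$-derivative is $\lessapprox\rho_jP_j^{-m}$. In the Hilbert--Schmidt norm,
\begin{equation}\label{HS}
\|O_Q(r)\|_{\mathrm{HS}}+\rho_j^{-1}\|\partial_rO_Q(r)\|_{\mathrm{HS}}\lessapprox P_j^{-m}\nu(Q)\lesssim P_j^{-m}\rho_j^b=P_j^\eta R^{-b}.
\end{equation}
In particular,
\begin{equation}\label{heavy}
\|O_Q(r)\|>R^{-b}\text{ for some }r\quad\Longrightarrow\quad\rho_j^b\lessapprox P_j^\eta\,\nu(Q).
\end{equation}

\begin{lemma}\label{inflate}
For $j\le J'$,
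\[ \cN_j(f,r)\lessapprox R^{-b}\|f\|^2+\sum_{j\le i<J'}\ \sup_{|r'-r|\le2D/\rho_i}|\langle O_i(r')f,f\rangle|. \]
\end{lemma}

\begin{proof}
We show that for $j<J'$,
\begin{equation}\label{onestep}
\cN_j(f,r)\lesssim|\langle O_j(r)f,f\rangle|+\lambda\sup_{|r'-r|\le D/\rho_{j+1}}\cN_{j+1}(f,r').
\end{equation}
The lemma follows by iteration, since $\lambda^J=D$ and $\cN_{J'}(f,r)\lesssim\rho_{J'}^b\|f\|^2\lessapprox R^{-b}\|f\|^2$.

Apply Cauchy--Schwarz over the colors and expand the squares. The terms with two distinct children give $\langle O_j(r)f,f\rangle$. The other terms are
\[ \int\wt\chi_{\kappa_j}(\om)|\wh{\Phi h}(r\om)|^2d\om,\qquad h=f\psi_{\bk'}\nu_q, \]
where $q\in\cD_{j+1}$ and $\bk=(\kappa_j,\bk')$. Here $\Phi$ is the smooth function that defines $\psi_{\kappa_j}$ on $q$, multiplied by a bump adapted to $q$.

The function $\wh\Phi$ is negligible outside a plate of thickness $\lambda/\rho_{j+1}$ in the direction of $\kappa_j$ and width $\lambda/(\al_j\rho_j)=\lambda D^{-2}R\al_j$. The translate of this plate by $r\om$, for $\om\in20\kappa_j$, lies in
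\[ S=\{\xi:\ \xi/|\xi|\in30\kappa_j,\ \ ||\xi|-r|\lesssim\lambda/\rho_{j+1}\}. \]
We may thus replace $h$ by $h_1$, where $\wh{h_1}=1_S\wh h$. The function $\Phi h_1$ is supported in a ball of radius $O(\rho_{j+1})$. The Agmon--H\"ormander trace inequality gives
\[ \int|\wh{\Phi h_1}(r\om)|^2d\om\lesssim\rho_{j+1}R^{1-d}\|\Phi h_1\|_2^2\lesssim\rho_{j+1}\int_{|r'-r|\lesssim\lambda/\rho_{j+1}}\int_{30\kappa_j}|\wh h(r'\om)|^2d\om\,dr'. \]
For fixed $\bk'$, the caps $30\kappa_j$ overlap boundedly and lie in $10\kappa_{j+1}$. Summing over $\kappa_j$, $\bk'$ and $q$ proves \eqref{onestep}.
\end{proof}

If $f$ is supported in one cube of $\cD_j$, then $\langle O_if,f\rangle=0$ for $i<j$. For such $f$, Lemma~\ref{inflate} and \eqref{HS} give
\begin{equation}\label{crude}
\cN_i(f,r)\lessapprox P_j^{-m}\rho_j^b\|f\|^2\qquad(i\le j).
\end{equation}

\section{Counting the exceptional radii}\label{s7}

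\begin{lemma}\label{few}
There is $C_1=C_1(d)$ such that, for $j\le J-K$ and $Q\in\cD_j$, the set of $r\sim R$ with $\|O_Q(r)\|>R^{-b}$ is covered by $\lesssim P_j^{C_1\eta}$ intervals of length $1/\rho_j$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_j$, $P=P_j$ and $L=J-j$, so $P=D^L$. We may assume that the set is not empty.

\textbf{Step 1: rescaling.} Dilate $Q$ to the unit cube, keeping the name $Y$ for the image of $Q\cap Y$. Let $\sigma$ be the image of $\rho^{-b}\nu_Q$, which has total mass $\lesssim1$. All operators below act on $L^2(\sigma|_Y)$. For $0\le i\le L$, put
\[ \varphi(i)=n_{j+i}-bj-mi. \]
A dyadic $D^{-i}$-cube that meets $Y$ has $\sigma$-measure $D^{-mi-\varphi(i)}$, up to a factor $D$. By \eqref{frost}, \eqref{uniform} and \eqref{heavy},
\begin{equation}\label{phi}
-2\le\varphi(i)\le\eta L+di+C,\qquad\varphi(i+1)\ge\varphi(i)-m.
\end{equation}

Put $\tau=r\rho\sim P$. By the discussion after \eqref{kernel}, the rescaled operator has kernel
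\[ D^C\rho^bP^{-m}\sum_\pm A_\tau^\pm(y,y')e^{\pm i\tau|y-y'|},\qquad|A_\tau^\pm|\le1,\quad|\partial_\tau A_\tau^\pm|\lessapprox P^{-1}, \]
up to a negligible error. The derivative bound holds because $\om\cdot(y-y')=\pm|y-y'|+O(\al_j^2)$ on the caps that contribute. The amplitudes are supported in a set $\mathcal G\subset Y\times Y$ independent of $\tau$. Each pair in $\mathcal G$ lies in two children that do not touch, and its line satisfies \eqref{light1} for both of them.

Split the range of $\tau$ into $O(P^{3\eta})$ intervals of length $P^{1-3\eta}$, and freeze the amplitudes on each. This changes them by $\lessapprox P^{-3\eta}$. Since $R^{-b}=\rho^bP^{-m-\eta}$, it suffices to prove that $|T|_1\lesssim P^{C\eta}$, where $T$ is the set of $\tau$ in one such interval with
\[ \|A(y,y')e^{i\tau|y-y'|}\|_{\mathrm{op}}\ge P^{-2\eta}. \]
Here $A$ is fixed and $|A|\le1_{\mathcal G}$. The other sign follows by conjugation.

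\textbf{Step 2: cancellation at lower frequencies.} Let $w=\lceil12\eta L/\ga\rceil$, which is at most $L$ for small $\eta$. For $w\le z\le L$, let $W_z$ be the indicator of the union of the products $u\times u'$ of dyadic $D^{-z}$-cubes that meet $\mathcal G$. We claim that if $z+w\le t\le L$ and $D^t\le|\tau|<D^{t+1}$, then
\begin{equation}\label{bias}
\|W_z(y,y')e^{i\tau|y-y'|}\|_{\mathrm{op}}\lessapprox D^{-\ga w+\varphi(z)-\min_{[z,t]}\varphi}.
\end{equation}

Assume $\tau>0$, and put $s=D^{-z}$ and $\al=\max\{s,(\tau s)^{-1}\}$. Then $\tau^{-1/2}\le\al\le D^{-w}$. On $u\times u'$ the kernel equals $H(y-y')$, where $H(v)$ is $e^{i\tau|v|}$ times a bump of radius $O(s)$ centered at a point $v_0$ with $|v_0|\ge D^{-1}$. By stationary phase in the angular variables,
\[ |\wh H|\lessapprox s\min\{s^{2m},\tau^{-m}\}. \]
Moreover, $\wh H(\xi)$ is negligible outside a sector on which $||\xi|-\tau|\lessapprox s^{-1}$ and the angle between $\xi$ and $v_0$ is $\lessapprox\al$.

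Fix $u$ and $\xi$. The cubes $u'$ whose sectors contain $\xi$ all lie within $D^C\al$ of the line through one pair in $\mathcal G$ with first point in $u$. By \eqref{light1} their total $\sigma$-measure is $\lessapprox\al^p$, so there are $\lessapprox\al^ps^{-m}D^{\varphi(z)}$ of them. The same holds with $u$ and $u'$ interchanged.

Next, let $f$ be supported in $u\cap Y$ and let $\tau'\sim\tau$. The decay of the Fourier transform of surface measure and Schur's test give
\[ \int|\wh{f\sigma}(\tau'\om)|^2d\om\lesssim\|f\|^2\sup_y\int_{u\cap Y}\frac{d\sigma(y')}{(1+\tau|y-y'|)^m}\lessapprox\tau^{-m}D^{-\min_{[z,t]}\varphi}\|f\|^2. \]
Write each block of the bilinear form on the Fourier side and apply Cauchy--Schwarz. The norm in \eqref{bias} is
\[ \lessapprox s\min\{s^{2m},\tau^{-m}\}\cdot\al^ps^{-m}D^{\varphi(z)}\cdot s^{-1}\tau^{2m}\cdot\tau^{-m}D^{-\min_{[z,t]}\varphi}=\al^{p-m}D^{\varphi(z)-\min_{[z,t]}\varphi}. \]
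Since $p-m=\ga$, this proves \eqref{bias}.

\textbf{Step 3: large values.} Suppose that $\tau_1,\dots,\tau_N\in T$, and that for some $z$,
\begin{equation}\label{diff}
\|W_ze^{i(\tau_l-\tau_{l'})|y-y'|}\|_{\mathrm{op}}\le P^{-5\eta}\qquad(l\ne l').
\end{equation}
We claim that $N\lesssim P^{4\eta}$.

Choose unit vectors $f_l,g_l$ with $\iint Ae^{i\tau_l|y-y'|}f_l(y)g_l(y')\,d\sigma d\sigma\ge P^{-2\eta}$. Put $U=(\sum|f_l|^2)^{1/2}$ and $V=(\sum|g_l|^2)^{1/2}$, so that $\int U\,d\sigma\int V\,d\sigma\lesssim N$. Since $|A|\le W_z$, Cauchy--Schwarz gives
\[ N^2P^{-4\eta}\lesssim N\iint\frac{W_z(y,y')}{U(y)V(y')}\Big|\sum_lf_l(y)g_l(y')e^{i\tau_l|y-y'|}\Big|^2d\sigma(y)d\sigma(y'), \]
with $0/0=0$. Expand the square. We have $\sum_{l,l'}\|f_l\overline{f_{l'}}/U\|^2=N$, and likewise for the $g_l$. So the terms with $l\ne l'$ contribute at most $NP^{-5\eta}$ to the integral. For the terms with $l=l'$, note that
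\[ \sum_l\Big(\int\frac{|f_l|^2}U\,d\sigma\Big)^2\le\sum_l\int\frac{|f_l|^2}{U^2}\,d\sigma\lesssim1, \]
and likewise for the $g_l$. These terms contribute $O(1)$. Hence $NP^{-4\eta}\lesssim NP^{-5\eta}+1$, which proves the claim.

\textbf{Step 4: choice of scales.} Let $\varphi_*=\min_{[w,L]}\varphi$ and $z_0=L$. For $i\ge1$, let $z_i$ be the least integer $z\in[w,L]$ with $\varphi(z)\le\varphi_*+i\ga w/2$. This sequence is nonincreasing. By \eqref{phi}, $\varphi(w)-\varphi_*\le(d+1)w$. So $z_{i_*}=w$ for $i_*=2(d+1)/\ga$, which depends only on $d$.

By the minimality of $z_{i-1}$ (or of $\varphi_*$, if $i=1$) and by \eqref{phi},
\[ \varphi(z_i)-\min_{[z_i,z_{i-1}]}\varphi\le\ga w/2+m. \]
Also $D^{-\ga w/2}\le P^{-6\eta}$. Thus \eqref{bias} implies \eqref{diff}, with $z=z_i$, whenever all the differences have size between $D^{z_i+w}$ and $D^{z_{i-1}}$. By Step 3, an interval of length $D^{z_{i-1}}$ contains $\lesssim P^{4\eta}$ points of any $D^{z_i+w}$-separated subset of $T$. Therefore
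\[ |T|_{D^{z_i}}\lesssim D^wP^{4\eta}\,|T|_{D^{z_{i-1}}}. \]
Iterating from $|T|_{D^L}\le1$, we get $|T|_1\lesssim D^w(D^wP^{4\eta})^{i_*}\le P^{C\eta}$.
\end{proof}

\section{An estimate for a single wave}\label{s8}

We use the following theorem of Wolff \cite{W99} for $d=2$ and of Du and Zhang \cite{DZ} for $d\ge3$. If $d/2<a<d$ and $\mu$ is supported in the unit cube with $\mu(B(x,t))\lesssim t^a$, then for every $\epsilon>0$,
\begin{equation}\label{DZ}
\int\Big|\int_{S^{d-1}}h(\om)e^{ir\om\cdot x}d\om\Big|^2d\mu(x)\lesssim_\epsilon r^{-(d-1)a/d+\epsilon}\|h\|_2^2.
\end{equation}

\begin{lemma}\label{wave}
Let $c_1=\ga/(8d^2)$. If $j\le J-K$ and $f$ is supported in $Q\in\cD_j$ with $\|f\|=1$, then
\[ \int|F_{f,r}|^2d\mu\lessapprox P_j^{-c_1}\rho_j^b. \]
\end{lemma}

\begin{proof}
Write $\rho=\rho_j$ and $P=P_j$. By \eqref{top} and \eqref{crude},
\begin{equation}\label{total}
\sum_\bk\|F_\bk\|_2^2\lessapprox P^{-m}\rho^b.
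\end{equation}

\textbf{Case 1:} $\rho\ge R^{-1/(4d)}$. Write $\sum F_\bk$ in polar coordinates on the Fourier side, and use \eqref{sector}, \eqref{total}, and \eqref{DZ} with $\epsilon=1/J$. We obtain
\[ \int|F_{f,r}|^2d\mu\lessapprox R^{2m}R^{-2ma/d}P^{-m}\rho^b=R^{-m(2a-d)/d}\rho^{-m}\rho^b. \]
Here $m(2a-d)/d\ge(1-2\eta)/4\ge1/5$ and $\rho^{-m}\le R^{1/8}$, which is more than enough.

\textbf{Case 2:} $R^{-1/2}\le\rho<R^{-1/(4d)}$. Put $\beta=D\rho\ge\al_0$. Cover the sphere by boundedly overlapping caps $\Omega$ of radius $\beta$, and assign each chain to one cap that contains the center of $\kappa_0$. Let $F_\Omega$ be the sum of the corresponding $F_\bk$, and let $X_\Omega$ be the set of $x\in\supp\mu$ with $F_\Omega(x)\ne0$. The set $X_\Omega$ lies within $O(\beta)$ of a ray from $Q$ in the direction of $\Omega$. So these sets overlap boundedly, and $\mu(X_\Omega)\lessapprox\beta^p$ by \eqref{light2}.

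Let $\chi$ be a bump adapted to $\Omega$ and equal to $1$ on $20\Omega$, and put $H(v)=\int\chi(\om)e^{ir'\om\cdot v}d\om$. Polar coordinates, $TT^*$ and Schur's test give
\[ \int|F_\Omega|^2d\mu\lessapprox R^{2m}\|F_\Omega\|_2^2\sup_{r'\sim R,\ x}\int_{X_\Omega}|H(x-x')|\,d\mu(x'). \]
Let $s=\max\{|v|,(R\beta^2)^{-1}\}$. Then $|H(v)|\lesssim(Rs)^{-m}$, and $H(v)$ is negligible unless $v$ lies within $D\beta s$ of the axis of $\Omega$. For each dyadic $s$, the relevant points $x'$ are covered by $O(\beta^{-1})$ balls of radius $D\beta s$. Put $a_0=m+1-\eta<a$. The $\mu$-measure of these points is
\[ \lessapprox\min\{\beta^p,\beta^{a_0-1}s^{a_0}\}\le s^m\beta^{m+(\ga(1-\eta)-m\eta)/a_0}\le s^m\beta^{m+\ga/(2d)}. \]
Here we took the geometric mean with weights $1-m/a_0$ and $m/a_0$, and assumed $\eta\le\ga/(2m+2)$. Sum over $s$ and $\Omega$ and use \eqref{total}:
\[ \int|F_{f,r}|^2d\mu\lessapprox R^m\rho^{m+\ga/(2d)}P^{-m}\rho^b=\rho^{\ga/(2d)}\rho^b\le R^{-c_1}\rho^b. \]

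\textbf{Case 3:} $\rho<R^{-1/2}$. Let $i=2j-J$. Then $0<i\le j$, $P_i=P^2$ and $\al_i=D/P$. Fix $y_Q\in Q$ and $x\in\supp\mu$, and put $e=\om(x,y_Q)$. Since $\rho<\al_0$, only $O(1)$ chains have $F_\bk(x)\ne0$. For such a chain, with tail $\bk'=(\kappa_i,\dots,\kappa_{J'})$, we have
\begin{gather*}
F_\bk(x)=\int H(y)e^{-ire\cdot y}f(y)\psi_{\bk'}(y)\,d\nu(y),\\
H(y)=\zeta_Q(y)\,e^{ir(|x-y|+e\cdot y)}\chi_\bk(\om(x,y))\prod_{l<i}\psi_{\kappa_l}(y).
\end{gather*}
Here $\zeta_Q$ is a bump adapted to $Q$, and each $\psi_{\kappa_l}$ stands for the smooth function that defines it on $Q$. Every factor of $H$ is smooth at scale $\rho$, because $R\rho^2<1$, $\al_0>\rho$, and $\al_l\rho_l=DP_l^{1/2}/R\ge\rho$ for $l<i$. Hence
\[ |F_\bk(x)|^2\lesssim\rho^d\int_{|\xi-re|\le\lambda/\rho}|\wh{f\psi_{\bk'}\nu}(\xi)|^2d\xi. \]
On this ball, $\xi/|\xi|\in10\kappa_i$ and $||\xi|-r|\le\lambda/\rho$.

The points $x$ at which a given tail $\bk'$ contributes lie within $O(\al_i)$ of one line that satisfies \eqref{light2}. So they have $\mu$-measure $\lessapprox P^{-p}$. Summing over $\bk'$ and using \eqref{crude}, we get
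\[ \int|F_{f,r}|^2d\mu\lessapprox P^{-p}\rho^{d-1}R^{d-1}\sup_{r'\sim R}\cN_i(f,r')\lessapprox P^{-p+2m-m}\rho^b=P^{-\ga}\rho^b.\qedhere \]
\end{proof}

\section{Proof of Proposition \ref{good}}\label{s9}

We choose $c_d\le c_1/(4C_1+20)$, small enough also for the earlier conditions on $\eta$. All of these depend only on $d$.

The negative frequencies of $\Lambda g$ are treated by conjugation, so consider
\[ g^+(y,t)=\int_{r\sim R}c_r(y)e^{irt}dr, \]
the part of $\Lambda g$ with positive frequencies. We have $|g^+|\lesssim1$ and $\int\|c_r\|^2dr\lesssim1$. The quantity to be estimated is $\iint F_{c_r,r}\,d\mu'\,dr$.

\textbf{Step 1: the exceptional subspaces.} For each $j\le J-K$, tile $\R$ by intervals $I$ of length $D^4/\rho_j$. Take a smooth partition of unity $\{\phi_I\}$ with $\phi_I\ge0$ supported in $3I$. We use only the intervals relevant to $r\sim R$.

For $Q\in\cD_j$, define $V_{Q,I}\subset L^2(\nu|_{Q\cap Y})$ as follows. Take a net in $5I$ with spacing $\rho_j^{-1}P_j^{-2\eta}$. Let $V_{Q,I}$ be spanned by the eigenvectors of $O_Q(r)$, for $r$ in the net, whose eigenvalues exceed $R^{-b}$ in absolute value. By \eqref{HS},
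\begin{equation}\label{V}
\dim V_{Q,I}\lessapprox P_j^{4\eta},\qquad|\langle O_Q(r)f,f\rangle|\le2R^{-b}\|f\|^2\quad(f\perp V_{Q,I},\ r\in5I).
\end{equation}
By Lemma~\ref{few}, for each $Q$ there are $\lesssim P_j^{C_1\eta}$ intervals $I$ with $V_{Q,I}\ne0$.

Given intervals $\mathbf I=(I_0,\dots,I_{J-K})$, one from each level, let $\Pi_j$ be the orthogonal projection onto the span of the spaces $V_{Q,I_i}$ with $i\ge j$ and $Q\in\cD_i$. Put $\Pi_{J-K+1}=0$. The operator $\Pi_j-\Pi_{j+1}$ is an orthogonal projection that depends only on $I_j,\dots,I_{J-K}$. It is a direct sum over $Q\in\cD_j$, and its block on $Q$ has rank at most $\dim V_{Q,I_j}$. We decompose
\begin{equation}\label{split}
c_r=\sum_{\mathbf I}\Big(\prod_{i\ge0}\phi_{I_i}(r)\Big)(1-\Pi_0)c_r+\sum_{j\le J-K}\ \sum_{I_j,\dots,I_{J-K}}\Big(\prod_{i\ge j}\phi_{I_i}(r)\Big)(\Pi_j-\Pi_{j+1})c_r.
\end{equation}

\textbf{Step 2: the first sum.} Let $f=(1-\Pi_0)c_r$, where $r\in3I_i$ for all $i$. Apply \eqref{top} and Lemma~\ref{inflate}. For $i\le J-K$, the radii that occur at level $i$ lie in $5I_i$, so \eqref{V} applies. For $i>J-K$, \eqref{HS} gives $\|O_i\|\lessapprox D^KR^{-b}$. Hence $\sum_\bk\|F_\bk\|_2^2\lessapprox D^KR^{-b}\|c_r\|^2$. By \eqref{sector} and Plancherel's theorem,
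\[ \Big|\int F_{f,r}\,d\mu'\Big|^2\lessapprox D^KR^{-b}\|c_r\|^2\int_{||\xi|-r|\le D^3}|\wh{\mu'}(\xi)|^2d\xi. \]
The ball condition gives $\int_{|\xi|\lesssim R}|\wh{\mu'}|^2\lesssim R^{d-a}$. By Cauchy--Schwarz in $r$, the first sum in \eqref{split} contributes
\[ \lessapprox(D^KR^{d-a-b})^{1/2}. \]
Since $R=D^{K^2}$ and $a+b>d$, the contribution is $\lesssim D^{-d-1}$ for large $K$.

\textbf{Step 3: the second sum.} Fix $j$, $Q\in\cD_j$, and $I=I_j$ with $V_{Q,I}\ne0$. There are $O(1)$ choices of the longer intervals for which $\phi=\prod_{i\ge j}\phi_{I_i}$ is not zero, and $\phi$ is then a bump adapted to $I$. Take an orthonormal basis of the range of the block of $\Pi_j-\Pi_{j+1}$ on $Q$. A basis vector $f$ contributes
\begin{equation}\label{channel}
\iint h(|x-y|)f(y)M(x,y)\,d\nu(y)\,d\mu'(x),\qquad h(t)=\int\phi(r)\langle c_r,f\rangle e^{irt}dr.
\end{equation}
The function $h$ is the convolution of $t\mapsto\langle g^+(\cdot,t),f\rangle$ with a kernel of $L^1$ norm $O(1)$. Since $g^+$ is bounded,
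\[ \|h\|_\infty\lesssim\|f\|_{L^1(\nu)}\le\nu(Q)^{1/2}. \]

For fixed $x$, the distances $|x-y|$ with $y\in Q$ lie in an interval of length $O(\rho_j)$. Multiply $h$ by a bump equal to $1$ on that interval. The Fourier transform of the product is $O(\rho_j\|h\|_\infty)$, and it has negligible mass outside $5I$. By Fourier inversion and Lemma~\ref{wave}, the absolute value of \eqref{channel} is
\[ \lesssim\nu(Q)^{1/2}\rho_j\int_{5I}\int|F_{f,r}|\,d\mu\,dr\lessapprox\nu(Q)^{1/2}\rho_j^{b/2}P_j^{-c_1/2}\lessapprox P_j^{\eta-c_1/2}\nu(Q). \]
The last step uses \eqref{heavy}.

Now sum over the $\lessapprox P_j^{4\eta}$ basis vectors, the $\lesssim P_j^{C_1\eta}$ intervals, the cubes $Q$, and the levels $j$. The second sum in \eqref{split} contributes
\[ \lessapprox\sum_{j\le J-K}P_j^{(C_1+5)\eta-c_1/2}\lesssim D^{-Kc_1/4}. \]
For large $K$, this contribution is also $\lesssim D^{-d-1}$. This proves Proposition~\ref{good}, and with it Theorem~\ref{main}. \qed

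\begin{thebibliography}{99}
\bibitem{BG} V. Bentkus and F. G\"otze. On the lattice point problem for ellipsoids. \emph{Acta Arith.} 80 (1997), 101--125.
\bibitem{BIY} W. Burstein, A. Iosevich and A. Yavicoli. Falconer's conjecture through descent and chaining. arXiv:2611.14867.
\bibitem{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang. New improvement to Falconer distance set problem in higher dimensions. arXiv:2309.04103.
\bibitem{DZ} X. Du and R. Zhang. Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions. \emph{Ann. of Math.} 189 (2019), 837--861.
\bibitem{F82} K. J. Falconer. Hausdorff dimension and the exceptional set of projections. \emph{Mathematika} 29 (1982), 109--115.
\bibitem{F85} K. J. Falconer. On the Hausdorff dimensions of distance sets. \emph{Mathematika} 32 (1985), 206--212.
\bibitem{GLW} S. Gan, B. Liu and S. Wu. Lebesgue measure of distance sets and $L^2$ ball inflation. arXiv:2610.05015.
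\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang. On Falconer's distance set problem in the plane. \emph{Invent. Math.} 219 (2020), 779--830.
\bibitem{ILLLR} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta. On the proof of Falconer distance conjecture. arXiv:2611.13789.
\bibitem{L19} B. Liu. An $L^2$-identity and pinned distance problem. \emph{Geom. Funct. Anal.} 29 (2019), 283--294.
\bibitem{L26} B. Liu. Lebesgue measure of distance sets with regular pins and multi-scale Mizohata--Takeuchi-type estimates. Preprint, 2026.
\bibitem{M87} P. Mattila. Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets. \emph{Mathematika} 34 (1987), 207--228.
\bibitem{M15} P. Mattila. \emph{Fourier Analysis and Hausdorff Dimension}. Cambridge University Press, 2015.
\bibitem{Mon} H. L. Montgomery. \emph{Ten Lectures on the Interface Between Analytic Number Theory and Harmonic Analysis}. Amer. Math. Soc., 1994.
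\bibitem{OAI} OpenAI. The Falconer distance conjecture in all dimensions. Preprint, github.com/openai/math, 2026.
\bibitem{O19} T. Orponen. On the dimension and smoothness of radial projections. \emph{Anal. PDE} 12 (2019), 1273--1294.
\bibitem{PS} Y. Peres and W. Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. \emph{Duke Math. J.} 102 (2000), 193--251.
\bibitem{S23} P. Shmerkin. A non-linear version of Bourgain's projection theorem. \emph{J. Eur. Math. Soc.} 25 (2023), 4155--4204.
\bibitem{SW} P. Shmerkin and H. Wang. On the distance sets spanned by sets of dimension $d/2$ in $\R^d$. \emph{Geom. Funct. Anal.} 35 (2025).
\bibitem{W99} T. Wolff. Decay of circular means of Fourier transforms of measures. \emph{Int. Math. Res. Not.} (1999), 547--567.
\end{thebibliography}

\end{document}
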